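\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bG}{\mathbf G}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bK}{\mathbf K}
\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}
\newcommand{\bX}{\mathbf X}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
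\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Eigenvalue condition numbers for non-Hermitian polynomials in independent Ginibre matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a noncommutative polynomial, $X$ a tuple of independent $N\times N$ complex Ginibre matrices and $c$ a free circular system. We determine how sensitive the eigenvalues of $P(X)$ are inside the spectrum of $P(c)$. If $P$ is not composite, the squared condition number of an eigenvalue near $z$, divided by $N$, converges in law and in mean to $\kappa(z)/\gamma$. Here $\gamma$ has the Gamma law of parameter $2$ and $\kappa$ is given explicitly in terms of $P(c)$. This proves, for all such polynomials, a formula predicted in 1999 by Janik, N\"orenberg, Nowak, Papp and Zahed. For composite polynomials that formula can fail, and we identify the correct limit. We also show that polynomial observables have deterministic limits in every bulk eigenvector.
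\end{abstract}

\section{Introduction}
\subsection{Previous results}

A complex Ginibre matrix is an $N\times N$ matrix with independent standard complex Gaussian entries, divided by $\sqrt N$. Let $M$ be an $N\times N$ matrix with simple eigenvalues $\lambda_1,\dots,\lambda_N$, right eigenvectors $\mathsf r_i$ and left eigenvectors $\mathsf l_i$. The \emph{diagonal overlap}, or squared condition number, of $\lambda_i$ is
$$O_i=\frac{\|\mathsf l_i\|^2\|\mathsf r_i\|^2}{|\la \mathsf l_i,\mathsf r_i\ra|^2}.$$
To first order, a perturbation of norm $\delta$ can move $\lambda_i$ by $\delta\sqrt{O_i}$. For a normal matrix $O_i=1$. Chalker and Mehlig \cite{CM} found that $O_i$ has mean of order $N$ for a Ginibre matrix, and its law was obtained twenty years later. Throughout, $\gamma$ is a random variable with density $xe^{-x}$ on $(0,\infty)$, so that $\E\gamma^{-1}=1$.

\begin{theorem}[\cite{BD,F1}]\label{th:gin}
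For a complex Ginibre matrix conditioned on $\lambda_1=z$, with $|z|<1$, the variable $O_1/N$ converges in law to $(1-|z|^2)/\gamma$.
\end{theorem}

Related results are known for the spherical and truncated unitary ensembles \cite{Du}, for matrices with independent entries \cite{Os}, and for additive deformations of such matrices \cite{CEHS,Zh}.

A general prediction was made in \cite{JNNPZ}. Suppose that $M_N$ converges in $*$-distribution to an element $x$ of a tracial $C^*$-probability space $(\mathcal A,\phi)$, and put
\begin{equation}\label{eq:v}
v(z)=\lim_{\eps\downarrow0}\ \eps\,\phi\Big(\big((z-x)^*(z-x)+\eps^2\big)^{-1}\Big).
\end{equation}
The prediction is that, for natural random matrix models,
\begin{equation}\label{eq:JNNPZ}
\frac1{N^2}\,\E\sum_{i}O_i\,\delta_{\lambda_i}\ \longrightarrow\ \frac1\pi\,v(z)^2\,dz ,
\end{equation}
where $dz$ is area measure. The right-hand side was computed for $R$-diagonal $x$ in \cite{BNST}, and products of Ginibre matrices were examined in \cite{BSV}.

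The basic models of free probability are polynomials in independent matrices. Belinschi, Bordenave, Capitaine and C\'ebron \cite{BBCC} studied their eigenvalues outside the spectrum of the limiting operator, and gave a condition for these outliers to be stable. They pointed out that even the limiting distribution of the other eigenvalues was unknown. For Ginibre matrices it was found in \cite{CGH} in degree two, and recently by Han in general; see also \cite{CKMYZ}.

\begin{theorem}[{\cite[Theorem 1.2]{H1}}]\label{th:han}
Let $P$ be a noncommutative polynomial, $X$ a tuple of independent complex Ginibre matrices and $c$ a free circular system. The empirical spectral measure of $P(X)$ converges weakly, in probability, to the Brown measure of $P(c)$.
\end{theorem}

This locates the eigenvalues inside the spectrum but says nothing about their stability. To our knowledge, neither \eqref{eq:JNNPZ} nor the law of $O_i$ has been established for general polynomials, even of degree two.

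\subsection{Assumptions and results}

We make the following assumptions.
\begin{itemize}
\item[{\bf (X1)}] $X=(X_1,\dots,X_u)$ is a tuple of independent $N\times N$ complex Ginibre matrices.
\item[{\bf (P1)}] $P\in\C\la x_1,\dots,x_u\ra$ is nonconstant and not \emph{composite}. That is, $P$ is not of the form $h(P_0)$ with $P_0\in\C\la x_1,\dots,x_u\ra$ and $h$ a univariate polynomial of degree at least $2$.
\end{itemize}
Set $M_N=P(X)$. By \cite[Section 2]{BV}, a nonconstant polynomial takes, for every large $N$, a value with $N$ distinct nonzero eigenvalues. Hence the spectrum of $M_N$ is almost surely simple. Let $c=(c_1,\dots,c_u)$ be a free circular system, let $\mu$ be the Brown measure of $P(c)$, and define $v$ by \eqref{eq:v} with $x=P(c)$.

\begin{proposition}\label{pr:bulk}
Assume {\bf (P1)}. There is a finite set $\cE\subset\C$ outside which the limit $v(z)$ exists. The set $\cB=\{z\notin\cE: v(z)>0\}$ is open, $v$ is continuous on $\cB$, and $\mu(\cB)=1$.
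\end{proposition}

We call $\cB$ the \emph{bulk}. Borel sets $B_N$ are said to \emph{shrink to} $z$ if $\sup_{w\in B_N}|w-z|\to0$, and $|B|$ denotes the area of $B$. Our main result is the following.

\begin{theorem}\label{th:main}
Assume {\bf (X1)} and {\bf (P1)}. Then $\mu$ has a continuous positive density $\rho$ on $\cB$. Put
$$\kappa(z)=\frac{v(z)^2}{\pi\rho(z)}.$$
Let $B_N$ shrink to $z\in\cB$, with $|B_N|\ge N^{-D}$ for some fixed $D$. For every continuous function $g$ on $[0,\infty)$ with at most linear growth,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\frac1{N|B_N|}\,\E\sum_{\lambda_i\in B_N}g\Big(\frac{O_i}{N}\Big)=\rho(z)\,\E\, g\Big(\frac{\kappa(z)}{\gamma}\Big).
\end{equation}
In particular \eqref{eq:JNNPZ} holds in $\cB$, on every polynomial scale.
\end{theorem}

Every nonconstant polynomial can be written as $h(P_0)$, with $h$ univariate and $P_0$ satisfying {\bf (P1)}. We therefore obtain the limit law without any condition on $P$.

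\begin{corollary}\label{co:all}
Assume {\bf (X1)}, and let $P=h(P_0)$ be as above. Let $I$ be uniform in $\{1,\dots,N\}$ and independent of $X$. Then $(\lambda_I,O_I/N)$ converges in law to $(h(Z),\kappa_0(Z)/\gamma)$. Here $Z$ is independent of $\gamma$, its law is the Brown measure of $P_0(c)$, and $\kappa_0$ is the function associated with $P_0$.
\end{corollary}

We will first prove a result on eigenvectors which does not require Gaussian entries. Consider a sequence of $u$-tuples $X^N$ of $N\times N$ matrices such that
\begin{itemize}
\item[{\bf (S)}] $\limsup_N\|Q(X^N)\|\le\|Q(c)\|$ for every $*$-polynomial $Q$.
\end{itemize}
This holds almost surely under {\bf (X1)} by \cite{HT}. For the i.i.d.\ matrices with finite fourth moment considered in \cite{BBCC}, see \cite{BeC} and \cite[Section 5.2]{BBCC}.

\begin{theorem}\label{th:vec}
Assume {\bf (S)} and {\bf (P1)}. Let $z\in\cB$ and $y=z-P(c)$. Let $\lambda_N\to z$ be eigenvalues of $P(X^N)$, with unit right and left eigenvectors $\mathsf r_N,\mathsf l_N$. For every $*$-polynomial $Q$,
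$$\la \mathsf r_N,Q(X^N)\mathsf r_N\ra\to\lim_{\eps\downarrow0}\frac{\phi\big(Q(c)(y^*y+\eps^2)^{-1}\big)}{\phi\big((y^*y+\eps^2)^{-1}\big)},\qquad \la \mathsf l_N,Q(X^N)\mathsf r_N\ra\to0 .$$
The first limit also holds for $\mathsf l_N$, with $yy^*$ in place of $y^*y$.
\end{theorem}

Theorem \ref{th:main} concerns expectations. We do not treat the edge of the spectrum, or polynomials that involve adjoints or deterministic matrices.

The proofs start from an irreducible linearization of $z-P$. We show that, in all representations of the $C^*$-algebra of $c$, its null vectors define one and the same state. This gives Theorem \ref{th:vec}. We then write the joint law of the left and right null vectors by two applications of the Kac--Rice formula. A finite rank change of $X$ shows that their rescaled inner product is asymptotically a size-biased complex Gaussian variable, which explains the variable $\gamma$.

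Section \ref{sec:ex} contains examples. Section \ref{sec:free} gives the result on null vectors, and Section \ref{sec:lin} the linearization and the proof of Proposition \ref{pr:bulk}. Theorems \ref{th:vec} and \ref{th:main} are proved in Sections \ref{sec:vec} and \ref{sec:main}.

\section{Related results and examples}\label{sec:ex}

Several of our tools have precedents. Kac--Rice formulas for eigenvectors are used in \cite{F2}, and for Gaussian block band matrices in \cite{H2}. The relation between overlaps and the derivative of the logarithmic potential in the variance of the noise goes back to \cite{BGNTW}. Irreducible pencils were related to irreducible polynomials in \cite{HKV}. They are central in \cite{H1}, where the dimension gain that we use in Section \ref{sec:weight} also appears. The Dyson equation of Section \ref{sec:free} was analysed in \cite{AK} under a flatness assumption, which linearizations do not satisfy in general. Our factorization on Fock space is in the spirit of \cite{Le}, and determinant formulas related to \eqref{eq:bethe} can be found in \cite{MS}.

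The condition {\bf (P1)} is mild. It holds if $P$ has degree one in some variable, or if the leading homogeneous part of $P$ is not a proper power. The function $v$ is computed from the finite system \eqref{eq:D} below. In the examples we ignore the finite set $\cE$.

\subsection{Example 1}
Let $P=x_1\cdots x_u$. The system \eqref{eq:D} has a diagonal solution. For $0<|z|<1$ it gives $v^2=|z|^{2/u-2}(1-|z|^{2/u})$ and $\rho=|z|^{2/u-2}/(\pi u)$. Thus
$$\kappa(z)=u\,(1-|z|^{2/u}).$$
For $u=1$ this is the scale in Theorem \ref{th:gin}.

\subsection{Example 2}
Let $P=x_1x_2-x_2x_1$. For $0<|z|<\sqrt2$, define $\theta\in(0,1)$ by $\theta(1+\theta)=|z|^2$. The solution of \eqref{eq:D} is again diagonal, and
$$v^2=\frac{1-\theta}{1+\theta},\qquad \rho=\frac1{\pi(1+2\theta)},\qquad \kappa=\frac{(1-\theta)(1+2\theta)}{1+\theta}.$$

\subsection{Example 3}
The operators $c_1^2$ and $c_1c_2$ have the same $*$-distribution \cite{HL}, hence the same functions $v$ and $\rho$. For $X_1X_2$ the limit of $O_i/N$ near $z$ is $2(1-|z|)/\gamma$. The matrix $X_1^2$ has the eigenvectors of $X_1$, so for it the limit is $(1-|z|)/\gamma$. Hence \eqref{eq:JNNPZ} is wrong by a factor $2$ for $X_1^2$. In particular it does not follow from convergence in $*$-distribution, and {\bf (P1)} cannot be dropped from Theorem \ref{th:main}.

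\section{Free Probability Theory}\label{sec:free}
\subsection{Basic definitions}

Inner products are linear in the second variable, $\Tr$ is the unnormalized trace, and $\cM_m=\cM_m(\C)$. We usually omit tensor signs. The orthogonal projection onto a subspace $E$ is written $\Pi_E$. For $x,x'\in\C^m\otimes H$ with components $x_a,x'_a\in H$, let
$$[x,x']=\big(\la x'_b,x_a\ra\big)_{a,b}\in\cM_m,\qquad [x]=[x,x].$$
Then $[\theta x,\theta'x']=\theta[x,x']\theta'^*$ for $\theta,\theta'\in\cM_m$, and $\Tr[x,x']=\la x',x\ra$.

We realize the circular system on full Fock space as $c_j=s_j+t_j^*$, where $s_1,\dots,s_u,t_1,\dots,t_u$ are creation operators \cite{VDN}. These are isometries with orthogonal ranges. A \emph{representation} means a unital $*$-representation of $C^*(c)$ on a Hilbert space $H$, and we keep the notation $c_j$ for the images. After enlarging $H$, we may assume that it is the restriction of a representation of $C^*(s,t)$ \cite[2.10.2]{Di}.

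Consider a pencil $L=K-\sum_j\zeta_jx_j$ with $K,\zeta_j\in\cM_m$ and $K$ invertible. Put
$$\eta(B)=\sum_j\zeta_jB\zeta_j^*,\qquad \eta^*(B)=\sum_j\zeta_j^*B\zeta_j,\qquad \Phi(B)=K^{-1}\eta(B)K^{-*}.$$
We call $L$ \emph{irreducible} if the matrices $K^{-1}\zeta_j$ are not all zero and have no common invariant subspace other than $0$ and $\C^m$. The adjoint pencil is then irreducible too. The ranges of the $\zeta_j$ span $\C^m$, as do those of the $\zeta_j^*$, so $\eta$ and $\eta^*$ preserve positive definiteness. By \cite{EH}, the spectral radius $R$ of $\Phi$ is a simple eigenvalue, the adjoint of $\Phi$ has a positive definite eigenvector for $R$, and $(\id+\Phi)^{m-1}(B)\ge c_0\Tr(B)I$ for all $B\ge0$. The constant $c_0>0$ is locally uniform in $L$. Consequently, for $\tau>0$,
\begin{equation}\label{eq:irr}
B\ge0,\quad \Phi(B)\le \tau B\quad\Longrightarrow\quad B\ge c_0(1+\tau)^{1-m}\Tr(B)\,I .
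\end{equation}
The \emph{Dyson equation} of $L$ is the following system for positive definite $V,W\in\cM_m$:
\begin{equation}\label{eq:D}
V^{-1}=\alpha+K\beta^{-1}K^*,\qquad W^{-1}=\beta+K^*\alpha^{-1}K,\qquad \alpha=\eta(W),\quad\beta=\eta^*(V).
\end{equation}

\subsection{Null vectors of an irreducible pencil}

\begin{proposition}\label{pr:null}
Let $L$ be irreducible and let $(V,W)$ solve \eqref{eq:D}. There are linear functionals $\psi,\psi'$ on the $*$-polynomials $Q$ with coefficients in $\cM_m$ such that, in every representation and for all $r,r'\in\ker L(c)$ and $l,l'\in\ker L(c)^*$, the following hold.
\begin{enumerate}
\item[(i)] $\la r',Q(c)r\ra=\psi(Q)\la r',r\ra$, $\ \la l',Q(c)l\ra=\psi'(Q)\la l',l\ra$ and $\la l,Q(c)r\ra=0$.
\item[(ii)] $[r,r']=\la r',r\ra W/\Tr W$ and $[l,l']=\la l',l\ra V/\Tr V$.
\item[(iii)] If $r\ne0$ and $\theta_0r=\sum_j\theta_jc_jr$ with $\theta_0,\theta_j\in\cM_m$, then $\theta_0=\Theta'K$ and $\theta_j=\Theta'\zeta_j$ for some $\Theta'\in\cM_m$.
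\item[(iv)] If $r\neq0$, $\Theta\in\cM_m$ and $L(c)\Theta r=0$, then $\Theta$ is scalar.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i) and (ii) it is enough to prove the following for scalar $*$-polynomials $Q$. The matrix $[Q(c)r,r']$ is the product of a number depending only on $r,r'$ and of a matrix depending only on $Q$, equal to $W$ for $Q=1$. The same holds for $l,l'$ with $V$, and $[Q(c)r,l]=0$. These claims and (iii) are unaffected if $L$ is replaced by $\alpha^{-1/2}L\beta^{-1/2}$. So we assume $\alpha=\beta=I$.

Write $a_1,\dots,a_{2u}$ for $s_1,\dots,s_u,t_1,\dots,t_u$, and let $k\mapsto\bar k$ exchange the indices of $s_j$ and $t_j$. Set
$$Z_j=\begin{pmatrix}0&\zeta_j\\0&0\end{pmatrix},\quad Z_{\bar\jmath}=Z_j^*,\quad
\bK=\begin{pmatrix}0&K\\K^*&0\end{pmatrix},\quad \bJ=\begin{pmatrix}I&0\\0&-I\end{pmatrix},$$
and $\bS=\sum_kZ_ka_k$, $\bG=(\bK-i)^{-1}$, $\Omega=\diag(V,W)$. For $B\in\cM_{2m}$ we have
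$$\bS^*B\bS=\sum_kZ_kBZ_k^*=\diag\big(\eta(B_{22}),\eta^*(B_{11})\big)=:\Sigma(B).$$
By \eqref{eq:D}, $\Omega=\bG^*\bG=\bG\bG^*=(\bG-\bG^*)/2i$, $\Sigma(\Omega)=I$ and $\Sigma(\bG)=iI$. Moreover $\bJ\bG\bJ=-\bG^*$ and $\bJ Z_k\bJ=-Z_k$. Hence $\bU=\bG\bS$ and $\bU'=\bG^*\bS=\bJ\bU\bJ$ are isometries, and
$$\begin{pmatrix}0&L(c)\\L(c)^*&0\end{pmatrix}=\bK-\bS-\bS^*=(1-\bU'^*)\,\bG^{-1}(1-\bU).$$

Let $x$ be in the kernel of this operator. The vector $\tilde x=\bG^{-1}(1-\bU)x$ is fixed by $\bU'^*$, hence by the isometry $\bU'$. So $\bS\tilde x=(\bK+i)\tilde x$ and $(1-\bU)\tilde x=-2i\bG\tilde x$. It follows that $x+\tilde x/2i$ and $\bJ\tilde x$ are fixed by $\bU$. Thus $x=x_1+\bJ x_2$ with $x_1,x_2$ fixed by $\bU$. Taking $x=(0,r)$ or $x=(l,0)$, we see that $r$ is the lower component of a fixed vector of $\bU$, and that $l$ is the upper component of one.

Let $x,x'$ be fixed by $\bU$. Then
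\begin{equation}\label{eq:ann}
a_k^*x=\bG Z_kx ,
\end{equation}
and $[x,x']$ is a fixed point of $\mathcal K(B)=\bG\Sigma(B)\bG^*$. So is $\Omega$. We claim that the fixed space of $\mathcal K$ has dimension one. It suffices to show that every Hermitian fixed point $b$ of the unital map $\mathcal K^*(b)=\Sigma(\bG^*b\bG)$ is scalar. Such a $b$ is block diagonal, and
$$\sum_k(b\bG Z_k-\bG Z_kb)^*(b\bG Z_k-\bG Z_kb)=\mathcal K^*(b^2)-b^2 .$$
The right-hand side has trace zero against $\Omega>0$. So $b$ commutes with each $\bG Z_k$, and also with $\bG^*Z_k$ after conjugation by $\bJ$. The ranges of the $Z_k$ span $\C^{2m}$, so $\bG^{-1}b\bG=\bG^{-*}b\bG^*=:b'$. Subtracting the two identities $(\bK\pm i)b=b'(\bK\pm i)$ gives $b=b'$. Hence $b$ commutes with $\bK$ and with the $Z_k$. Its lower block then commutes with all $K^{-1}\zeta_j$, and $b$ is scalar by irreducibility. This proves the claim, so $[x,x']=\varkappa\,\Omega$ for some $\varkappa\in\C$.

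The $*$-polynomials in $c$ are spanned by the Wick products
$$\mathsf w=\sum_{p=0}^na_{k_1}\cdots a_{k_p}\,a^*_{\bar k_{p+1}}\cdots a^*_{\bar k_n}.$$
By \eqref{eq:ann},
$$[\mathsf wx,x']=\varkappa\sum_{p=0}^n\bG Z^*_{k_n}\cdots\bG Z^*_{k_{p+1}}\,\Omega\,Z^*_{k_p}\bG^*\cdots Z^*_{k_1}\bG^* .$$
Since $\Omega=(\bG-\bG^*)/2i$, the sum telescopes. With $T=\bG Z^*_{k_n}\bG\cdots Z^*_{k_1}\bG$ we obtain
$$[\mathsf wx,x']=\varkappa\,(T+\bJ T\bJ)/2i .$$
The matrix $T+\bJ T\bJ$ is block diagonal and depends only on $\mathsf w$. This proves (i) and (ii). Assertion (iv) follows from (ii) applied to $\Theta r$ and $r$.

For (iii), let $x=(w,r)$ be fixed by $\bU$. Then $[w]$ and $[r]$ are positive definite. The equation $(\bK-i)x=\bS x$ gives $iw=Kr-\sum_j\zeta_js_jr$, and \eqref{eq:ann} gives $t_j^*r=iW\zeta_j^*w$. With $\Theta'=\sum_j\theta_jW\zeta_j^*$, the assumed relation becomes
$$(\theta_0-\Theta'K)r=\sum_j(\theta_j-\Theta'\zeta_j)s_jr .$$
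Applying $t_k^*$ yields $(\theta_0-\Theta'K)W\zeta_k^*=0$ for all $k$, so $\theta_0=\Theta'K$. Applying $s_k^*$ then yields $\theta_k=\Theta'\zeta_k$.
\end{proof}

\section{Linearization trick}\label{sec:lin}

From now on {\bf (P1)} holds. Subtracting a constant, we assume $P(0)=0$.

\subsection{An irreducible linearization}

Every polynomial can be written uniquely as $f=f(0)+\sum_jx_j\,\partial_jf$. Let $\cQ$ be the span of the polynomials $\partial_{j_1}\cdots\partial_{j_k}P$ with $k\ge1$. It contains $1$. Choose a basis $q_1=1,q_2,\dots,q_m$ of $\cQ$, adapted to the filtration by degree, with $q_a(0)=0$ for $a\ge2$. Define $\zeta_j\in\cM_m$ by
$$\partial_jP=\sum_b(\zeta_j)_{1b}\,q_b,\qquad \partial_jq_a=\sum_b(\zeta_j)_{ab}\,q_b\quad(a\ge2),$$
and set
$$K_z=\diag(z,1,\dots,1),\qquad L_z=K_z-\sum_j\zeta_jx_j .$$
If $q$ is the column $(q_a)$, then $L_zq=(z-P)e_1$. The lower right block of size $m-1$ of $L_z$ is unipotent and triangular. The Schur complement formula therefore gives
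\begin{equation}\label{eq:schur}
L_z=\mathsf A\,\diag(z-P,I_{m-1})\,\mathsf B,\qquad \mathsf Ae_1=e_1,\quad e_1^T\mathsf B=e_1^T,
\end{equation}
where $\mathsf A,\mathsf B$ are invertible polynomial matrices that do not depend on $z$. We have $q=\mathsf B^{-1}e_1$ and $\det L_z(X)=\det(z-P(X))$. Put $p=e_1^T\mathsf A^{-1}$. The null vectors of $L_z(X)$ and of $L_z(X)^*$ are $r=q(X)r_1$ and $l=p(X)^*l_1$, where $r_1$ and $l_1$ are right and left eigenvectors of $P(X)$ for the eigenvalue $z$.

Let $\cE$ consist of $0$, of the $z$ for which $z-P$ is a product of two nonconstant polynomials, and of the $z$ for which
\begin{equation}\label{eq:exc}
L_z\Theta-\Theta'L_z=e_{11}\quad\text{for some }\Theta,\Theta'\in\cM_m .
\end{equation}

\begin{lemma}\label{le:lin}
The set $\cE$ is finite. For $z\notin\cE$ the pencil $L_z$ is irreducible. The entries of $p$ are linearly independent.
\end{lemma}

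\begin{proof}
Vol\v{c}i\v{c}'s free Bertini theorem \cite[Theorem A]{Vo} states that, under {\bf (P1)}, $z-P$ factors for only finitely many $z$. If \eqref{eq:exc} holds with $z\neq0$, then $\Tr(z-P(X))^{-1}=N\Tr(\Theta-\Theta')$ whenever the inverse exists. Taking $X=0$ shows that this value is $N/z$. Now fix $X$ such that $P(X)$ has a nonzero eigenvalue. Then $\Tr(z-P(X))^{-1}-N/z$ is a nonzero rational function of $z$, so \eqref{eq:exc} holds for finitely many $z$.

Let $z\notin\cE$. Identify a row vector $\theta$ with $\theta q\in\cQ$. Right multiplication by $K_z^{-1}\zeta_j$ becomes the operator $D_jf=\partial_jf+f(0)\partial_jP/z$. Let $\cQ'\ne0$ be invariant under all $D_j$, and let $f_*\in\cQ'$ be nonzero of least degree. If $f\in\cQ'$ and $f(0)=0$, then $f=\sum_jx_jD_jf$, and the $D_jf\in\cQ'$ have smaller degree. Hence $f_*(0)\neq0$, say $f_*(0)=1$. Applying the same remark to $f-f(0)f_*$, we find by induction on the degree that $\cQ'\subset\C\la x\ra f_*$. Therefore
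$$1-P/z=f_*-\sum_jx_jD_jf_*\in\C\la x\ra f_* .$$
Since $\deg f_*<\deg P$ and $z-P$ does not factor, $f_*=1$. So $\cQ'$ contains $\partial_jP=zD_j1$ and is invariant under the $\partial_j$. Thus $\cQ'=\cQ$.

Finally, let $p\theta=0$ with $\theta\in\C^m$. The constant term gives $\theta_1=0$. From $pL_z=(z-P)e_1^T$ we get $p\zeta_j\theta=0$ for all $j$. These vectors $\theta$ thus form a proper subspace invariant under the $K_z^{-1}\zeta_j$, and this subspace must be zero.
\end{proof}

Let $R(z)$ be the spectral radius of the map $\Phi$ associated with $L_z$. It is real analytic on $\C\setminus\cE$, being a simple eigenvalue. It tends to $0$ at infinity, because the matrices $K_z^{-1}\zeta_j$ tend to strictly triangular ones. Replacing $P(x)$ by $P(\sqrt t\,x)$, with $t>0$, multiplies $\zeta_j$ by $\sqrt t$ and $R$ by $t$, and does not change $\cE$.

\subsection{The Dyson equation; proof of Proposition \ref{pr:bulk}}

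For $y=z-P(\sqrt t\,c)$ put
$$U_\eps(z,t)=\phi\log(y^*y+\eps^2),\qquad U=\lim_{\eps\downarrow0}U_\eps,\qquad v_\eps=\eps\,\phi\big((y^*y+\eps^2)^{-1}\big).$$
Then $U(z,t)=\int\log|z-\lambda|^2\,d\mu_t(\lambda)$, where $\mu_t$ is the Brown measure of $P(\sqrt t\,c)$ \cite{Br}. Unless stated otherwise, $t=1$.

\begin{lemma}\label{le:dyson}
Let $z\notin\cE$. The following hold, with locally uniform constants.
\begin{enumerate}
\item[(i)] For $\eps\le1$ we have $v_\eps\le C$ and $\partial_zU_\eps=1/z+O(v_\eps^2)$. Moreover $\limsup_{\eps\to0}v_\eps^2\le C(R(z)-1)_+$.
\item[(ii)] If $R(z)>1$, the Dyson equation of $L_z$ has a unique solution $(V,W)$ with $V_{11}=W_{11}$. It is continuous in $z$, and $v(z)=V_{11}>0$.
\item[(iii)] If $R(z)>1$, then $U(z,\cdot)$ is differentiable at $1$, with derivative $\Tr(\eta(W)V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:schur}, the operator
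$\begin{pmatrix}\eps e_{11}&L_z(c)\\-L_z(c)^*&\eps e_{11}\end{pmatrix}$
is invertible. Let $G$ be the image of its inverse under $\id\otimes\phi$. The diagonal blocks of $G$ are
$$V_\eps=(\id\otimes\phi)\big(p^*\eps(yy^*+\eps^2)^{-1}p\big),\qquad W_\eps=(\id\otimes\phi)\big(q\,\eps(y^*y+\eps^2)^{-1}q^*\big).$$
They are positive definite, since the entries of $p$ and those of $q$ are linearly independent. Both have $(1,1)$ entry $v_\eps$. The $(1,1)$ entry of the lower left block of $G$ is $\partial_zU_\eps$. The equation for operator-valued semicircular elements \cite{HRS} applies after adding $\delta I$ to the operator. Letting $\delta\to0$ gives
\begin{equation}\label{eq:Deps}
G^{-1}=\begin{pmatrix}\alpha_\eps&K\\-K^*&\beta_\eps\end{pmatrix},\qquad \alpha_\eps=\eps e_{11}+\eta(W_\eps),\quad\beta_\eps=\eps e_{11}+\eta^*(V_\eps),
\end{equation}
with $K=K_z$. In particular the first two equations of \eqref{eq:D} hold for these matrices. We claim that
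\begin{equation}\label{eq:bethe}
U_\eps=\log\det G^{-1}-\Tr(\eta(W_\eps)V_\eps).
\end{equation}
Indeed $d\log\det G^{-1}=\Tr(V_\eps\,d\alpha_\eps)+\Tr(W_\eps\,d\beta_\eps)$, so both sides have $\eps$-derivative $2v_\eps$. Both equal $2\log\eps+o(1)$ as $\eps\to\infty$. The same identity holds for all $t$, with $t\eta$ in place of $\eta$. Differentiating it in $t$ gives
\begin{equation}\label{eq:dt}
\partial_tU_\eps=\Tr(\eta(W_\eps)V_\eps).
\end{equation}

Let $\eps\le1$ and $\tilde\alpha=K^{-1}\alpha_\eps K^{-*}$, so that $W_\eps^{-1}=\beta_\eps+\tilde\alpha^{-1}$ and $W_\eps\le\tilde\alpha$. Since $V_\eps\le\alpha_\eps^{-1}$, we have $\Tr(\eta(W_\eps)V_\eps)\le m$. Since $\det G^{-1}=\det\alpha_\eps/\det W_\eps$, \eqref{eq:bethe} shows that $\det\tilde\alpha\le C\det W_\eps$. Hence $\Phi(W_\eps)\le\tilde\alpha\le CW_\eps$. By \eqref{eq:irr}, and the same argument for $V_\eps$, the four matrices $V_\eps,W_\eps,\alpha_\eps,\beta_\eps$ are comparable to $v_\eps I$. The bound on the trace now gives $v_\eps\le C$. The lower left block of $G$ is $(I-W_\eps\beta_\eps)K^{-1}$, whence the estimate on $\partial_zU_\eps$. Next,
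$$\Phi(W_\eps)-W_\eps+\eps|z|^{-2}e_{11}=\tilde\alpha-W_\eps=\tilde\alpha(\tilde\alpha+\beta_\eps^{-1})^{-1}\tilde\alpha$$
is comparable to $v_\eps^3I$. Pair this with the positive eigenvector of the adjoint of $\Phi$. We get
$$v_\eps^3=C_1(R-1)v_\eps+C_2\,\eps,$$
where $C_1,C_2$ stay between two positive constants. This proves (i), and shows that $v_\eps^2\ge(R-1)/C$.

Let $R(z)>1$. By these bounds, $(V_\eps,W_\eps)$ has limit points as $\eps\to0$, and each solves \eqref{eq:D} with $V_{11}=W_{11}$. Since $v_\eps\not\to0$, neither $y^*y$ nor $yy^*$ is invertible. The GNS construction then gives representations in which $L_z(c)$, respectively $L_z(c)^*$, has a nonzero null vector. By Proposition \ref{pr:null}(ii), any two solutions of \eqref{eq:D} are related by $(V,W)\mapsto(aV,bW)$ with $a,b>0$. The equation forces $ab=1$, so the normalized solution is unique. Convergence follows, and so does continuity in $(z,t)$, by compactness. Finally (iii) follows from \eqref{eq:dt} by dominated convergence.
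\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:bulk}]
By Lemma \ref{le:dyson}, $v$ exists off $\cE$, $\cB=\{z\notin\cE:R(z)>1\}$, and $v$ is continuous on $\cB$. Off $\cE$ we have $\pi\mu=\partial_{\bar z}(\partial_zU-1/z)$ and $|\partial_zU-1/z|\le C(R-1)_+$. So $\mu$ vanishes on $\{R<1\}$. Testing against a bump function shows that a disc of small radius $\delta$ centred on $\{R=1\}$ has mass $O(\delta^2)$, locally uniformly. The set $\{R=1\}$ has zero area, so it has zero mass. Finally, the distribution function of a nonconstant selfadjoint polynomial in free semicircular variables is H\"older continuous \cite{BM}. Applied to $y^*y$, this gives $U(z,1)>-\infty$ for every $z$. Hence $\mu$ has no atom, and $\mu(\cE)=0$.
\end{proof}

\section{Eigenvectors; proof of Theorem \ref{th:vec}}\label{sec:vec}

Given null vectors $r$ of $L_z(X)$ and $l$ of $L_z(X)^*$, we define three subspaces of $\C^N$ of bounded dimension:
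$$E=\operatorname{span}(r_1,\dots,r_m),\qquad E'=E+\sum_jX_jE,\qquad F=E'+\operatorname{span}(l_1,\dots,l_m).$$
An operator on $\C^N$ acts on $\C^m\otimes\C^N$ componentwise.

\begin{lemma}\label{le:eth}
Let $X^N$ satisfy {\bf (S)}, let $z_N\to z_0\in\cB$, and write $L=L_{z_N}(X^N)$.
\begin{enumerate}
\item[(i)] Assertions (i) and (ii) of Proposition \ref{pr:null}, for the pencil $L_{z_0}$, hold up to $o(1)$ for bounded sequences of vectors such that $Lr,Lr',L^*l,L^*l'\to0$.
\end{enumerate}
Suppose now that $r,l$ are unit vectors with $Lr=0$ and $L^*l=0$.
\begin{enumerate}
\item[(ii)] We have $\Pi_{E'}l\to0$. If $w\perp l$ is a unit vector and $L^*w\to0$, then $\Pi_Fw\to0$.
\item[(iii)] There is $c_1>0$ such that, for large $N$, $\|L\Theta r\|\ge c_1\dist(\Theta,\C I)$ for all $\Theta\in\cM_m$, and $\dist(e_{11}r,L\cM_mr)\ge c_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By {\bf (S)}, the tuples $X^N$ define a representation on the ultraproduct of the spaces $\C^N$ along any free ultrafilter. The sequences in (i) define null vectors there. So (i) follows from Proposition \ref{pr:null}.

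The vectors $r_a$ and $X_j^Nr_a$ satisfy the $m$ linear relations $Lr=0$. By Proposition \ref{pr:null}(iii), their limits satisfy no other relation. Hence every unit vector of $E'$ is a combination of them with bounded coefficients. By (i), they are asymptotically orthogonal to the components of $l$ and of $w$. Also $[l]$ has a positive definite limit and $[w,l]\to0$. This gives (ii).

The first bound in (iii) follows from Proposition \ref{pr:null}(iv). If the second failed, we would have $e_{11}r=L_{z_0}(c)\Theta r$ in some ultraproduct. By Proposition \ref{pr:null}(iii), there would be $\Theta'$ with $K_{z_0}\Theta-e_{11}=\Theta'K_{z_0}$ and $\zeta_j\Theta=\Theta'\zeta_j$. This is \eqref{eq:exc}, which is excluded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:vec}]
Apply Lemma \ref{le:eth}(i) to the bounded vectors $q(X^N)\mathsf r_N$ and $p(X^N)^*\mathsf l_N$. We obtain $\la\mathsf l_N,Q\,\mathsf r_N\ra\to0$ and $\la\mathsf r_N,Q\,\mathsf r_N\ra\to\psi(e_{11}Q)/\psi(e_{11})$. The quotients in the statement define states $\omega_\eps$ on $C^*(c)$ with $\omega_\eps(y^*y)\le\eps/v_\eps\to0$. Every limit point of $\omega_\eps$ is therefore the vector state of a null vector of $y$. By Proposition \ref{pr:null}(i), its value on $Q$ is $\psi(e_{11}Q)/\psi(e_{11})$. Left eigenvectors are treated in the same way.
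\end{proof}

\section{Condition numbers; proof of Theorem \ref{th:main}}\label{sec:main}
\subsection{Ideas of the proof}

Assume {\bf (X1)}. By \cite{HT} and a diagonal argument, there are closed sets $\cG_N^0$ of $u$-tuples, of probability at least $1/2$ for large $N$, such that every sequence $X^N\in\cG_N^0$ satisfies {\bf (S)}. Let $\cG_N$ be the set of tuples at Hilbert--Schmidt distance at most $N^{-1/4}$ from $\cG_N^0$. Every sequence in $\cG_N$ still satisfies {\bf (S)}. Therefore the conclusions of Lemma \ref{le:eth} hold \emph{uniformly} over $X\in\cG_N$ and $z\in B_N$, whenever $B_N$ shrinks to a point of $\cB$. By Gaussian concentration,
\begin{equation}\label{eq:conc}
\mathbb P\big(\dist(X,\cG_N^0)\ge\tfrac13N^{-1/4}\big)\le e^{-c_2\sqrt N}
\end{equation}
for large $N$. The constant $c_2>0$ may decrease from line to line.

For an eigenvalue $\lambda$ of $M_N$, let $r,l$ be unit null vectors of $L_\lambda(X)$ and of its adjoint. Put $\xi=\sqrt N\la e_{11}r,l\ra$. The overlap of $\lambda$ satisfies
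\begin{equation}\label{eq:Oxi}
\frac{O}{N}=\frac{[r]_{11}[l]_{11}}{|\xi|^2}\le\frac1{|\xi|^2}.
\end{equation}
In sums over eigenvalues, $r,l,\xi$ refer to the eigenvalue being summed. Define
$$\bar\mu_N(B)=\frac1N\E\sum_{\lambda\in B}1,\qquad \bar s_N(B)=\frac1N\E\sum_{\lambda\in B}|\xi|^{-2},\qquad U_N(z,t)=\frac1N\E\log|\det(z-P(\sqrt t X))|^2 .$$
Theorem \ref{th:main} rests on two results. The first computes the total weight $\bar s_N$, and the second gives the law of $\xi$.

\begin{proposition}\label{pr:weight}
Let $\Gamma\subset\cB$ be compact and let $N$ be large.
\begin{enumerate}
\item[(i)] For $z\in\Gamma$, $U_N(z,t)$ is a convex function of $\log t$ with slope in $[0,m]$. For every Borel set $B\subset\Gamma$,
$$\frac\pi N\,\E\sum_{\lambda\in B}\frac{\Tr(\eta([r])[l])}{|\xi|^2}=\int_B\partial_tU_N(z,1)\,dz .$$
\item[(ii)] $\E\big[\mathbf 1_{X\notin\cG_N}\sum_{\lambda\in\Gamma}(1+|\xi|^{-2})\big]\le e^{-c_2\sqrt N}$.
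\end{enumerate}
\end{proposition}

On $\cG_N$ the trace in (i) is bounded below, by Lemma \ref{le:eth}. Hence
\begin{equation}\label{eq:sbound}
\bar s_N(B)\le C|B|+e^{-c_2\sqrt N}\qquad(B\subset\Gamma).
\end{equation}
Given sets $B_N$, let $\nu_N$ be the finite measure on pairs $(\lambda,X)$ defined by
$$\int\Xi\,d\nu_N=\frac1N\E\sum_{\lambda\in B_N}(1+|\xi|^{-2})\,\Xi(\lambda,X).$$
Its total mass is $|\nu_N|=\bar\mu_N(B_N)+\bar s_N(B_N)$.

\begin{proposition}\label{pr:gauss}
For every $z_0\in\cB$ there is $\sigma^2\in(0,\infty)$ with the following property. Suppose that, along some sequence of values of $N$, the sets $B_N$ shrink to $z_0$ and $|\nu_N|\ge N^{-D}$ for a fixed $D$. Then the law of $|\xi|^2$ under $\nu_N/|\nu_N|$ converges to the law with density proportional to $(1+x)e^{-x/\sigma^2}$ on $(0,\infty)$.
\end{proposition}

Integrating $x/(1+x)$ and $1/(1+x)$ against this law, we obtain in particular
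\begin{equation}\label{eq:ratio}
\bar\mu_N(B_N)/\bar s_N(B_N)\to\sigma^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\Gamma\subset\cB$ be compact. We first show that, for some $C$ and all large $N$,
\begin{equation}\label{eq:wegner}
\bar\mu_N(B)\le C|B|+C/N\quad\text{for all Borel sets }B\subset\Gamma .
\end{equation}
By a finite covering, it suffices to prove this for sets of diameter less than some $\delta_0$. If this failed for every $\delta_0$, there would be a subsequence and sets $B_N$ shrinking to a point of $\Gamma$ with $\bar\mu_N(B_N)/(|B_N|+1/N)\to\infty$. This contradicts \eqref{eq:sbound} and \eqref{eq:ratio}. Thus, on $\Gamma$, $\bar\mu_N$ is the sum of a measure with bounded density and a measure of mass $O(1/N)$.

Now let $B_N$ shrink to $z_0\in\cB$ with $|B_N|\ge N^{-D}$. Put $k_N(\lambda)=|B_N|^{-1}\int_{B_N}\log|z-\lambda|^2dz$. On the disc of small radius $\delta$ around $z_0$ we have $|k_N|\le C\log N$, and the integral of $|k_N|$ over this disc is $O(\delta^2|\log\delta|)$. Outside the disc, $k_N(\lambda)-\log|z_0-\lambda|^2\to0$ uniformly. The measures $\bar\mu_N$ have bounded first moments, and they converge to $\mu$ by Theorem \ref{th:han}. With \eqref{eq:wegner} we deduce that $\int k_N\,d\bar\mu_N\to U(z_0,1)$. The same argument applies to $P(\sqrt t\,x)$, whose bulk contains $z_0$ when $t$ is close to $1$. For each such $t$,
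$$\frac1{|B_N|}\int_{B_N}U_N(z,t)\,dz\to U(z_0,t).$$
By convexity and Lemma \ref{le:dyson}(iii), the derivatives at $t=1$ converge to $\Tr(\eta(W)V)$. On $\cG_N$ we have $[r]\to W/\Tr W$ and $[l]\to V/\Tr V$. So Proposition \ref{pr:weight} gives
$$\frac{\bar s_N(B_N)}{|B_N|}\to\frac{\Tr V\Tr W}\pi .$$
Proposition \ref{pr:gauss} therefore applies, and by \eqref{eq:ratio}
\begin{equation}\label{eq:rho}
\frac{\bar\mu_N(B_N)}{|B_N|}\to\rho(z_0):=\frac{\sigma^2\Tr V\Tr W}\pi>0 .
\end{equation}
On $\cG_N$, \eqref{eq:Oxi} reads
$$\frac ON=\frac{v(z_0)^2+o(1)}{\Tr V\Tr W\,|\xi|^2}=\big(\kappa(z_0)+o(1)\big)\frac{\sigma^2}{|\xi|^2}.$$
The function $g(O/N)/(1+|\xi|^{-2})$ is bounded, again by \eqref{eq:Oxi}. Integrating it against $\nu_N$, and using Propositions \ref{pr:weight}(ii) and \ref{pr:gauss}, yields \eqref{eq:main}.

It remains to identify $\rho$. Take for $B_N$ the disc of radius $1/N$ centred at $z_N$, where $z_N\to z_0$ is arbitrary. Since \eqref{eq:main} holds for every such sequence, its right-hand side is continuous in $z$, and the convergence for discs of radius $1/N$ is locally uniform in the centre. With $g=1$ and Theorem \ref{th:han}, this shows that $\rho$ is the density of $\mu$ on $\cB$. With $g(x)=x$ it gives \eqref{eq:JNNPZ}.
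\end{proof}

\begin{proof}[Proof of Corollary \ref{co:all}]
For $P=P_0$, integrate the locally uniform convergence just obtained against a test function, and use $\mu(\cB)=1$. In general $P(X)$ has simple spectrum, so it has the same eigenvectors as $P_0(X)$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:weight}}\label{sec:weight}

The map $w\mapsto\det L_z(wX)$ is a nonzero polynomial of degree at most $mN$, and the law of $X$ is invariant under multiplication by a phase. The first claim of (i) thus follows from Jensen's formula.

Let $f\ge0$ be smooth with compact support, and set
$$\mathfrak h(X)=\int f(z)\log|\det(z-P(X))|^2\,dz=\sum_\lambda(f*\log|\cdot|^2)(\lambda).$$
This function is continuous and plurisubharmonic, and $|\mathfrak h|\le CN\log(2+\|X\|)$. Let $\Delta=\sum\partial\bar\partial$, the sum being over all entries of $X$. Where the spectrum is simple, the eigenvalues are holomorphic and first order perturbation theory gives
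\begin{equation}\label{eq:lap}
\Delta\mathfrak h=\pi\sum_\lambda f(\lambda)\|\nabla\lambda\|^2=\pi N\sum_\lambda f(\lambda)\frac{\Tr(\eta([r])[l])}{|\xi|^2}.
\end{equation}
The Laplacian of a locally bounded plurisubharmonic function gives no mass to an algebraic hypersurface \cite[Chapter III]{De}. So \eqref{eq:lap} holds as an identity of measures. The heat equation gives $\partial_t\E\,\mathfrak h(\sqrt tX)=N^{-1}\E\Delta\mathfrak h$ at $t=1$. This proves (i).

For (ii), we first check that almost surely $[r]$ is invertible for all eigenvalues outside $\cE$. Suppose that $L_z(X)r=0$ and that $[r]$ has range $E_0$ of dimension $k$, with $0<k<m$. Then $K_zE_0\subset\sum_j\zeta_jE_0$. By irreducibility the latter space has dimension at least $k+1$. The equation $L_z(X)r=0$ thus imposes at least $(k+1)N$ independent linear conditions on $X$. The pairs $(z,r)$ depend on at most $kN+m^2$ parameters. For $N>m^2$, the corresponding tuples $X$ lie in a proper algebraic subset. The same argument applies to $[l]$.

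We use the Kac--Rice formula in the following form; see \cite[Chapter 6]{AW}. Let $\mathsf f(\tau,X)\in\C^d$ be holomorphic in $\tau$, which ranges over an open subset of $\C^d$, and affine in a Gaussian vector $X$. Suppose that $\mathsf f(\tau,X)$ has a density $\mathsf p_\tau$ for every $\tau$. For a Borel function $\Xi\ge0$, the expected sum of $\Xi(\tau,X)$ over the nondegenerate zeros of $\mathsf f(\cdot,X)$ is
$$\int \mathsf p_\tau(0)\,\E\big[\Xi\,|\det\partial_\tau\mathsf f|^2\,\big|\,\mathsf f=0\big]\,d\tau .$$
This is the area formula for the projection of the manifold $\{\mathsf f=0\}$ onto the variable $X$.

Apply it, in projective charts, to $(z,\C r)\mapsto L_z(X)r$. For a unit vector $r$, this Gaussian vector has mean $K_zr$ and covariance $\eta([r])\otimes I/N$. Let $\cJ$ be the Gram determinant of the restriction of $L_z(X)$ to $r^\perp$. The Jacobian is $|\xi|^2\cJ/N$. For $\Xi$ supported on $z\in\cB$ we obtain
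\begin{equation}\label{eq:KR}
\E\sum_\lambda\Xi=\frac1N\iint\Big(\frac N\pi\Big)^{mN}\frac{e^{-N\Tr T}}{\det\eta([r])^N}\ \E\big[\Xi\,|\xi|^2\cJ\,\big|\,L_zr=0\big]\,dr\,dz .
\end{equation}
Here $T=\eta([r])^{-1}K_z[r]K_z^*$ and $dr$ is the Fubini--Study volume.

We bound the contribution to (ii) of the eigenvalues for which the least eigenvalue $b$ of $[r]$ is smaller than $\delta$. Assume $m\ge2$, as there are none when $m=1$. The conditional mean of $X$ in \eqref{eq:KR} vanishes on $E^\perp$ and has squared Hilbert--Schmidt norm $\Tr T$. Hadamard's inequality gives
$$\E[\cJ\mid L_zr=0]\le C^N(1+\Tr T)^{m^2}.$$
The total volume of projective space, multiplied by $(N/\pi)^{mN}$, is at most $C^N$. For a uniform unit vector, $[r]$ has a density at most $C^N\det[r]^{N-m}$ on the positive matrices of trace one. The quantity $\E\sum|\xi|^{-2}$ over these eigenvalues is therefore at most
$$C^N\sup_{z\in\Gamma,\ b<\delta}\ b^{-m^2}\big(e^{-\Tr T}\det T\big)^N(1+\Tr T)^{m^2}.$$
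If $a$ is the least eigenvalue of $T$, then $\Phi([r])\le a^{-1}[r]$. By \eqref{eq:irr}, $\min(a,1)\le Cb^{1/m}$. Hence $e^{-\Tr T/2}\det T\le Cb^{1/m}$, and the last display is at most $C^N\delta^{N/m-m^2}$. This is less than $e^{-N}$ for a small fixed $\delta$. The same bound holds with $[l]$ in place of $[r]$.

For the remaining eigenvalues, $\Tr(\eta([r])[l])$ is bounded below. By \eqref{eq:lap} with $f\ge\mathbf 1_\Gamma$, the sum of their weights $|\xi|^{-2}$ is at most $C\Delta\mathfrak h$. Let $\chi$ be the convolution of the indicator of $\{\dist(X,\cG_N^0)>\frac23N^{-1/4}\}$ with a smooth bump of radius $\frac13N^{-1/4}$. Then $\chi=1$ outside $\cG_N$, $\chi$ is supported in the event \eqref{eq:conc}, and its first two derivatives are $O(N^C)$. Two integrations by parts against the Gaussian density give
$$\E[\chi\,\Delta\mathfrak h]\le N^C\,\E\big[|\mathfrak h|(1+\|X\|^2)\mathbf 1_{\operatorname{supp}\chi}\big]\le e^{-c_2\sqrt N}.$$
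The term $1$ in (ii) is handled directly by \eqref{eq:conc}. \qed

\subsection{Proof of Proposition \ref{pr:gauss}}

We write $L=L_z(X)$ and $K=K_z$, and $V,W,\alpha,\beta$ refer to the point $z_0$. By Proposition \ref{pr:weight}(ii), the set $\{X\notin\cG_N\}$ has $\nu_N$-measure $o(|\nu_N|)$. We will compare the density of $\nu_N$ at two configurations whose values of $\xi$ differ by a fixed number $s$.

\medskip\noindent{\bf Step 1: Joint law of the two null vectors.}

By \eqref{eq:KR}, $\nu_N$ is obtained by choosing $z\in B_N$ and $r$, conditioning $X$ on $Lr=0$, and weighting by $(1+|\xi|^2)\cJ$ on $\{\xi\ne0\}$. The condition involves only the restrictions of the $X_j$ to $E$. We call $(z,r,X|_E)$ the \emph{frame}. Put $\Pi=\Pi_{E^\perp}$. Before weighting, $\bX=(X_j\Pi)_j$ is a Gaussian map from $E^\perp$ to $\C^u\otimes\C^N$, with independent entries of variance $1/N$, independent of $X|_E$.

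We may assume that the kernel of $L$ on $\C^m\otimes E=\cM_mr$ is $\C r$, since otherwise $\cJ=0$. Then
$$\cH=(L\cM_mr)^\perp$$
depends only on the frame and has dimension $d+1$, where $d=m(N-m)$. We have $\cJ=\cJ_1\cJ_2$, where $\cJ_1$ depends only on the frame and $\cJ_2$ is the Gram determinant of $\Pi_\cH L$ restricted to $\C^m\otimes E^\perp$.

The line $\C l$ is the zero, in the projective space of $\cH$, of the map $l\mapsto\Pi L^*l\in\C^m\otimes E^\perp$. This Gaussian vector has mean $\Pi K^*l$ and covariance $\beta_l\otimes I/N$, where $\beta_l=\eta^*([l])$. The Jacobian at a zero is $\cJ_2$. We apply the Kac--Rice formula a second time. It is convenient to represent the line by a vector $l$ with uniform phase and with $\log\|l\|$ uniform, subject to $1\le\|l\|\le1+N^{-1/4}$. We keep the definition $\xi=\sqrt N\la e_{11}r,l\ra$, which changes $|\xi|$ by a factor $1+o(1)$. Given the frame, $\nu_N$ is then proportional to
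\begin{equation}\label{eq:dens}
\Big(1+\frac{|\xi|^2}{\|l\|^2}\Big)\frac{(\det\beta_l)^m}{\|l\|^2}\,e^{-N\mathcal F(l)}\,dl\ \ \cJ_2^2\ \mathbb Q_l(d\bX)
\end{equation}
on $\{\xi\neq0\}$. Here $dl$ is Lebesgue measure on this shell in $\cH$, $\mathbb Q_l$ is the Gaussian law of $\bX$ conditioned on $\Pi L^*l=0$, and
$$\mathcal F(l)=\log\det\beta_l+\Tr\big(\beta_l^{-1}K^*[\Pi l]K\big).$$

\medskip\noindent{\bf Step 2: A shift of the left vector.}

Since $L\cM_mr\subset\C^m\otimes E'$, we have $\cH=\cH_0\oplus(\C^m\otimes E'^\perp)$ with $\cH_0=\cH\cap(\C^m\otimes E')$. Write $l=l^0+l^1$ accordingly. Fix a small $\delta>0$. We work with the frames that satisfy the two bounds of Lemma \ref{le:eth}(iii), and with the vectors $l$ such that $\|l^0\|<\delta$ and $\|[l^1]-V/\Tr V\|<\delta$. For large $N$ this covers all configurations with $X\in\cG_N$. For such frames $\xi$ is a nonzero linear form on $\cH$, so the restriction to $\{\xi\ne0\}$ can be ignored.

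Define
$$\Lambda_l=\eta\big(\beta_l^{-1}-\beta_l^{-1}K^*[\Pi l]K\beta_l^{-1}\big)\otimes I+K\beta_l^{-1}K^*\otimes\Pi .$$
The function $\mathcal F$ depends smoothly on the two matrices $[l]$ and $[\Pi l]$. For small $h\in\cH_0$, their increments under $l\mapsto l+h$ are $O(\|h\|\|l^0\|+\|h\|^2)$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
\mathcal F(l+h)-\mathcal F(l)=2\operatorname{Re}\la h,\Lambda_ll\ra+\la h,\Lambda_lh\ra+O\big(\|h\|^2\|l^0\|^2+\|h\|^4\big).
\end{equation}
By \eqref{eq:D}, $\beta^{-1}-\beta^{-1}K_{z_0}^*VK_{z_0}\beta^{-1}=W$. Hence, for large $N$, $\Lambda_l$ is within $O(\delta)$ of
$$\Tr V\,\big(\alpha\otimes I+K_{z_0}\beta^{-1}K_{z_0}^*\otimes\Pi\big),$$
and within $o(1)$ of it when $X\in\cG_N$. So $\Lambda_l$ is uniformly positive. It preserves $\C^m\otimes E'$. There is therefore a unique $k_l\in\cH_0$ such that $\la k_l,\Lambda_lw\ra=\la e_{11}r,w\ra$ for all $w\in\cH$. By duality,
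$$\sigma_l^2:=\la k_l,\Lambda_lk_l\ra=\min_{\Theta\in\cM_m}\big\la e_{11}r-L\Theta r,\ \Lambda_l^{-1}(e_{11}r-L\Theta r)\big\ra .$$
This is bounded above and below. When $X\in\cG_N$, the inner products of the vectors $r_a$ and $X_jr_a$ converge by Lemma \ref{le:eth}(i), and $\Theta$ can be restricted to a bounded set by Lemma \ref{le:eth}(iii). Hence $\sigma_l^2$ converges, uniformly on $\cG_N$, to a number $\sigma^2>0$ depending only on $z_0$.

Fix $s\in\C$ and put
$$l'=l+\frac{s\,k_l}{\sigma_l^2\sqrt N}.$$
Then $\xi$ becomes $\xi+s$. The component $l^1$ is unchanged. The space $\cH_0$ has bounded dimension, and $k_l/\sigma_l^2$ has bounded derivative in $l^0$ on the ball $\|l^0\|<\delta$. So $l\mapsto l'$ is injective, with Jacobian $1+O(N^{-1/2})$. The vector $l'$ stays in the shell outside a set of measure $O(N^{-1/4})|\nu_N|$. When $X\in\cG_N$ we have $l^0\to0$ by Lemma \ref{le:eth}(ii), and \eqref{eq:taylor} gives
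\begin{equation}\label{eq:shift}
N\big(\mathcal F(l')-\mathcal F(l)\big)=\frac{|\xi+s|^2-|\xi|^2}{\sigma_l^2}+o(1).
\end{equation}

\medskip\noindent{\bf Step 3: The corresponding change of the matrices.}

The constraint $\Pi L^*l=0$ can be written as $\mathsf N_l^*\bX=\mathsf C_l$. Here $\mathsf N_l:\C^m\to\C^u\otimes F$ sends $e_b$ to $\sum_je_j\otimes(\zeta_j^*l)_b$, and the $b$-th row of $\mathsf C_l$ is $(\Pi K^*l)_b^*$. The matrix $\mathsf N_l^*\mathsf N_l$ is the transpose of $\beta_l$, so it has a bounded inverse. Under $\mathbb Q_l$, the map $\bX$ is the sum of its mean $\mathsf m_l=\mathsf N_l(\mathsf N_l^*\mathsf N_l)^{-1}\mathsf C_l$ and of a Gaussian map with values orthogonal to the range of $\mathsf N_l$.

The components of $l'$ also lie in $F$, and $\|l'-l\|=O(N^{-1/2})$. Choose measurably a unitary $\mathsf R$ that maps the range of $\mathsf N_l$ onto that of $\mathsf N_{l'}$, is the identity on $\C^u\otimes F^\perp$, and satisfies $\|\mathsf R-I\|=O(N^{-1/2})$. Set
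$$\bX'=\mathsf m_{l'}+\mathsf R(\bX-\mathsf m_l).$$
This bijection carries $\mathbb Q_l$ to $\mathbb Q_{l'}$. Let $L'$ and $\cJ_2'$ be the new values of $L$ and $\cJ_2$, and put
$$\cY=\Pi\Big(F+\sum_jX_j^*F\Big).$$
Then $L'-L$ vanishes on $\C^m\otimes\cY^\perp$ and takes its values in $\C^m\otimes F$. Its norm is $O(N^{-1/2})$ when $X\in\cG_N$.

\medskip\noindent{\bf Step 4: The determinant does not decrease.}

We show that
\begin{equation}\label{eq:det}
\cJ_2'\ge(1-o(1))\,\cJ_2\quad\text{outside a set of $\nu_N$-measure }o(|\nu_N|).
\end{equation}
Condition on the frame, on $l$, and on the matrices $\Pi_FX_j\Pi$. These data determine $\cY$. Condition also on the restrictions of the $X_j$ to $\cY^\perp$. Under $\mathbb Q_l$, the remaining blocks $\Pi_{F^\perp}X_j\Pi_\cY$ have independent Gaussian entries of variance $1/N$. By \eqref{eq:dens}, under $\nu_N$ their law is weighted by $\cJ_2^2$.

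Let $\cW$ be the orthogonal complement of $\C l+L(\C^m\otimes\cY^\perp)$. It is determined by the conditioning. Almost everywhere for $\nu_N$ its dimension is $n=m\dim\cY$, which is bounded. Let $A$ be the restriction of $\Pi_\cW L$ to $\C^m\otimes\cY$. Then
\begin{equation}\label{eq:JA}
\cJ_2=\cJ_3\,|\det A|^2,\qquad \cJ_2'\ge\cJ_3\,\big|\det\big(A+\Pi_\cW(L'-L)\big)\big|^2,
\end{equation}
where $\cJ_3$ is determined by the conditioning. The inequality holds because an orthogonal projection decreases Gram determinants.

A holomorphic polynomial $f$ of degree at most $k$ in independent complex Gaussian variables of variance $1/N$ satisfies $\E\|\nabla f\|^2\le kN\,\E|f|^2$. This follows from the orthogonality of monomials. Take $f=(\det A)^2$, as a function of the remaining blocks. Since the weight is proportional to $|f|^2$, we obtain
\begin{equation}\label{eq:fock}
\int\|\nabla\log\det A\|^2\,d\nu_N\le CN|\nu_N| .
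\end{equation}

Write the singular value decomposition of $A$ as $Ab_i=\tau_iw_i$. Then $\nabla\log\det A=-\sum_i\tau_i^{-1}g_i$. The entries of $g_i$ are the numbers $\la w_i,(\zeta_j\otimes ee'^*)b_i\ra$, where $e$ and $e'$ run over orthonormal bases of $F^\perp$ and $\cY$. Thus
$$\la g_{i'},g_i\ra=\Tr\big(\eta([b_i,b_{i'}])\,[\Pi_{F^\perp}w_{i'},\Pi_{F^\perp}w_i]\big).$$
By the definition of $\cW$, we have $w_i\perp l$ and $L^*w_i=\tau_ib_i$. Call $i$ \emph{small} if $\tau_i\le N^{-1/4}$. For $X\in\cG_N$ and small $i,i'$, Lemma \ref{le:eth} gives $\Pi_Fw_i\to0$ and
$$\la g_{i'},g_i\ra=\delta_{ii'}\frac{\Tr(\beta\,[b_i])}{\Tr V}+o(1).$$
The diagonal terms are bounded below, since $\beta>0$. The other indices contribute $O(N^{1/4})$ to the gradient. Hence, on $\cG_N$,
$$\|A^{-1}\|\le C\|\nabla\log\det A\|+CN^{1/4}.$$
By \eqref{eq:fock}, $N^{-1/2}\|A^{-1}\|$ is tight under $\nu_N/|\nu_N|$. Finally, on $\cG_N$,
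$$\|A^{-1}\Pi_\cW(L'-L)\|\le\frac C{\sqrt N}\sum_i\tau_i^{-1}\|\Pi_Fw_i\|\le CN^{-1/4}+o(1)\,\frac{\|A^{-1}\|}{\sqrt N}.$$
This tends to $0$ in probability. As $n$ is bounded, \eqref{eq:JA} gives \eqref{eq:det}.

\medskip\noindent{\bf Step 5: Conclusion.}

Let $\pi_N$ be the law of $\xi$ under $\nu_N/|\nu_N|$. The map $(l,\bX)\mapsto(l',\bX')$ is injective and preserves the frame. Change variables in \eqref{eq:dens}, and use \eqref{eq:shift} and \eqref{eq:det}. There is a set $\mathcal S_N$, whose complement has measure $o(|\nu_N|)$, such that for every Borel function $f\ge0$
\begin{equation}\label{eq:quasi}
\int f(\xi)\,d\nu_N\ge(1-o(1))\int_{\mathcal S_N}f(\xi+s)\,\frac{1+|\xi+s|^2}{1+|\xi|^2}\,e^{-(|\xi+s|^2-|\xi|^2)/\sigma_l^2}\,d\nu_N .
\end{equation}

Take $f=1$ and $s\in\{\pm1,\pm i\}$. If $|\xi|\ge\tau$, one of these four values satisfies $|\xi+s|^2-|\xi|^2\le1-\sqrt2\,\tau$. The fraction in \eqref{eq:quasi} is at least $1/3$. Therefore $\limsup_N\pi_N(|\xi|\ge\tau)\le Ce^{-\tau/C}$, and $(\pi_N)$ is tight.

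Write a limit point of $(\pi_N)$ as $(1+|\xi|^2)e^{-|\xi|^2/\sigma^2}\,\tilde\pi(d\xi)$. Passing to the limit in \eqref{eq:quasi}, we obtain
$$\int f(\xi)\,\tilde\pi(d\xi)\ge\int f(\xi+s)\,\tilde\pi(d\xi)$$
for every continuous $f\ge0$ with compact support and every $s\in\C$. Replacing $s$ by $-s$ shows that equality holds. So $\tilde\pi$ is translation invariant, and hence a multiple of Lebesgue measure. This identifies the limit of $\pi_N$ and proves the proposition. \qed

\end{document}
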